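\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fat}{Fat}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title[Herman rings and positive metric entropy]{Dynamics on projective K3 surfaces:\\ coexistence of Herman rings and positive metric entropy}
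\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct automorphisms of projective K3 surfaces that have both a Herman ring and positive entropy with respect to the canonical volume. Their Lyapunov exponents are nonzero outside a set of arbitrarily small volume. Thus positive metric entropy does not imply ergodicity, which answers a question of Tosatti. The examples lie near a tropical degeneration, along which the metric entropy converges to twice the mean exponent of a piecewise linear map of the sphere. Positivity holds on an open set of surfaces of degree $(2,2,2)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $T$ be an automorphism of a complex K3 surface $X$. It preserves the \emph{canonical volume} $\vol$, the probability measure proportional to $\Omega\wedge\overline\Omega$ for a holomorphic two-form $\Omega\neq0$. Two disjoint invariant sets describe opposite kinds of behavior. The \emph{Fatou set} $\Fat(T)$ is the largest open set on which the iterates are locally equicontinuous. The \emph{Pesin region} is the set where the Lyapunov exponent
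\[
\lambda^+(p)=\lim_{n\to\infty}\frac1n\log\|D_pT^n\|
\]
is positive. Pesin's formula \cite{Pesin} reads $h_{\vol}(T)=2\int\lambda^+\,d\vol$. Hence the metric entropy is positive exactly when the Pesin region has positive volume.

Cantat asked whether positive topological entropy forces $h_{\vol}(T)>0$ \cite[Chapter~3]{CantatThesis}, and Tosatti conjectured that it does when $X$ is projective \cite[Conjecture~7.1]{Tosatti}. The classical examples with positive metric entropy are the Kummer examples. They come from linear maps of tori, so they are ergodic and have empty Fatou set. Tosatti asked whether positive metric entropy always implies ergodicity \cite[Question~7.2]{Tosatti}.

On the regular side, McMullen found Siegel disks on non-projective K3 surfaces \cite{McMullen}. Recently Cao \cite{Cao} found \emph{Herman rings} on projective ones. These are invariant domains, biholomorphic to a product of two annuli, on which $T$ is conjugate to an irrational rotation. Cao asked whether his examples have positive metric entropy, and observed that this would answer Tosatti's question.

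For area-preserving maps of real surfaces, examples combining the two behaviors go back to Wojtkowski \cite{Wojtkowski} and Przytycki \cite{Przytycki}; see also Berger--Turaev \cite{BergerTuraev}. Our main result is that they also coexist on projective K3 surfaces.

\begin{maintheorem}\label{thm:A}
For every $\varepsilon>0$, there are a complex projective K3 surface $X$ and an automorphism $T$ of $X$ such that $\Fat(T)$ contains a Herman ring and the Pesin region has volume greater than $1-\varepsilon$. In particular, $\Fat(T)\neq\varnothing$ and $h_{\vol}(T)>0$.
\end{maintheorem}

The examples are given by explicit equations. For $t\in(0,1]$, $\theta\in[1,2]^2$, and $L>0$, put
\begin{align*}
P&=x+x^{-1}+y+y^{-1}+t\,(xy+x^{-1}y^{-1}),\\
Q&=e^{i\theta_1}x+e^{-i\theta_1}x^{-1}+e^{i\theta_2}y+e^{-i\theta_2}y^{-1}.
\end{align*}
Consider the surface of degree $(2,2,2)$ defined by
\begin{equation}\label{eq:surface}
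1+e^{-L/2}\,(Pz+Qz^{-1})=0 .
\end{equation}
The equation is quadratic in each variable. Exchanging the two roots gives birational involutions $\sigma_x,\sigma_y,\sigma_z$. For an even integer $m$, set
\begin{equation}\label{eq:word}
g_1=\sigma_y\circ\sigma_z,\qquad g_2=\sigma_x\circ\sigma_z,\qquad
T=g_2^{m^4}\circ g_1^{m^3}\circ g_2^{m^2}\circ g_1^{m}.
\end{equation}

\begin{maintheorem}\label{thm:B}
Fix a sufficiently large even integer $m$, and fix $t\in(0,1]$. For large $L$, the minimal model $X$ of \eqref{eq:surface} is a projective K3 surface, and $T$ is an automorphism of $X$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item\textup{\textbf{Metric entropy.}} As $L\to\infty$, uniformly in $\theta$,
\[
\vol\{\lambda^+\geq 9\log m\}\longrightarrow1,
\qquad h_{\vol}(T)\longrightarrow 2\lambda_{\tr}.
\]
Here $\lambda_{\tr}=10\log m+O(1)$ is the mean Lyapunov exponent of the piecewise linear map $T_{\tr}$ defined in Section~\ref{sec:twists}.
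\item\textup{\textbf{Herman rings.}} Suppose that $t$ is sufficiently small. For every large $L$, there is a value of $\theta$ for which $T$ has a Herman ring with a Diophantine rotation vector.
\item\textup{\textbf{Stability.}} Let $\varepsilon>0$ and let $L$ be large. For all equations of degree $(2,2,2)$ sufficiently close to \eqref{eq:surface}, the automorphism \eqref{eq:word} satisfies $\vol\{\lambda^+\geq9\log m\}>1-\varepsilon$.
\end{enumerate}
\end{maintheorem}

A Herman ring and the Pesin region are disjoint invariant sets. This gives a negative answer to \cite[Question~7.2]{Tosatti}.

\begin{corollary}\label{cor:ergodic}
There is an automorphism of a projective K3 surface for which the canonical volume has positive entropy and is not ergodic.
\end{corollary}

Let $\mu_T$ be the measure of maximal entropy. Cao showed that its support need not have full volume. In our examples the support is nevertheless large.

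\begin{corollary}\label{cor:support}
The automorphisms in Theorem~\ref{thm:A} satisfy $1-\varepsilon<\vol(\supp\mu_T)<1$.
\end{corollary}

\medskip
\noindent\textbf{Sketch of the proof.}
Use the coordinates $(\log x,\log y)/L$. As $L\to\infty$, the volume spreads uniformly over two copies of an octagon, and $T$ converges to a piecewise linear map $T_{\tr}$. Such tropical limits of K3 automorphisms were studied by Filip \cite{Filip}. We choose the equation so that $T_{\tr}$ is uniformly hyperbolic, while $T$ is close to a rotation on a torus $|x|=|y|=1$. The two requirements are compatible because this torus lies over a single point of the octagon. The KAM argument of Cao then produces a Herman ring around the torus.

The difficulty is to pass from $T_{\tr}$ to $T$. Orbits of $T$ occasionally come close to the corners of $T_{\tr}$, or to the Herman ring. There we have no invariant cones, and a short passage could cancel the expansion accumulated over an arbitrarily long time. We control this with two estimates. The first says that two long stretches of nearly full expansion cancel only on an exponentially small set. The second says that slow growth in the past and slow growth in the future are independent, up to a constant factor. Together they show that the volume $\beta_H$ of the points that become slow before time $H$ satisfies
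\[
\beta_H\leq \mathrm{const}\cdot\beta_H^2+o(1),
\]
uniformly in $H$. Induction on $H$ gives $\sup_H\beta_H=o(1)$.

This architecture comes from the recent proof by OpenAI of positive metric entropy for the standard map \cite{OpenAI}, and from Slijep\v cevi\'c's effective version \cite{Slijepcevic}. Those papers introduced the two kinds of estimate, the use of Hausdorff limits for the first one, and the quadratic inequality. Their results concern the standard family, and we use none of them. Here the dynamics has real dimension four, the expansion rate stays bounded while the surface degenerates, and the quadratic inequality is derived from the maximal ergodic theorem.

Our mechanism for excluding cancellations is the following. Record the slope of the stable direction along an unstable curve, modulo quadratic polynomials. Following Tsujii \cite{Tsujii} and Tsujii--Zhang \cite{TsujiiZhang}, we call this function a \emph{template}. Frequent cancellations would force a template of $T_{\tr}$ to agree with a template of $T_{\tr}^{-1}$ on a set of positive area. But the successive exponents $m,m^2,m^3,m^4$ can be read from the small-scale structure of a template, and the inverse map lists them in the opposite cyclic order.

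Section~\ref{sec:algebraic} constructs the surfaces and the Herman rings. Section~\ref{sec:tropical} studies the tropical model. Section~\ref{sec:local} collects local estimates, and Section~\ref{sec:volume} proves the two volume estimates. Section~\ref{sec:proofs} combines them. Section~\ref{sec:question} describes what remains open.

\medskip
\noindent\textbf{Notation and conventions.}
The letter $C$ and the symbol $O(\cdot)$ denote absolute constants. Constants $C_*,c_*>0$ may depend on $m$ and $t$. A term $o(1)$ tends to zero as $L\to\infty$, with $m$ and $t$ fixed. All estimates are uniform in $\theta$. A \emph{quadratic} is a complex polynomial of degree at most two in one variable. We write $p_j=T^j(p)$. We often use the maximal ergodic theorem in the form
\begin{equation}\label{eq:maximal}
\vol\Bigl\{p:\ \sup_{n\geq1}\frac1n\sum_{j=0}^{n-1}u(p_j)>s\Bigr\}\leq\frac1s\int u\,d\vol
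\qquad\text{for } u\geq0 .
\end{equation}

\section{The algebraic K3 construction}\label{sec:algebraic}

We first verify the K3 property and locate the canonical volume. We then construct the Herman rings.

\subsection{The family and its canonical volume}\label{sec:family}
Solving \eqref{eq:surface} for $z$ identifies the surface birationally with the double cover
\[
w^2=D,\qquad D=1-4e^{-L}PQ .
\]
We use the local coordinates $\xi=(\log x,\log y)/L$ and the form $\Omega=d\xi_1\wedge d\xi_2/w$. Write $(a,b)=\re\xi$, and put
\[
P^{\tr}=\max\{|a|,|b|,|a+b|\},\qquad Q^{\tr}=\max\{|a|,|b|\},\qquad
\Delta=\{P^{\tr}+Q^{\tr}\leq1\}.
\]
The set $\Delta$ is the octagon with vertices $\pm(\frac12,0)$, $\pm(\frac13,\frac13)$, $\pm(0,\frac12)$, $\pm(\frac12,-\frac12)$.

For a Laurent polynomial $R(x,y)\neq0$, let $\|R\|$ be the function on $(\C^*)^2$ given by the largest modulus of its terms. Up to a factor $C_*$,
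\begin{equation}\label{eq:sizeD}
\|D\|\asymp\max\bigl\{1,\ e^{L(P^{\tr}+Q^{\tr}-1)}\bigr\}.
\end{equation}
A \emph{box} is the preimage of a unit square under $(\log|x|,\log|y|)$, with Haar measure. If the exponents of $R$ lie in a fixed finite set, then
\begin{equation}\label{eq:remez}
\text{each moment of $\log(\|R\|/|R|)$ on a box is bounded independently of $R$ and the box.}
\end{equation}
This follows from the Remez inequality after translating the box to the origin and normalizing $R$.

\begin{lemma}\label{lem:D}
For large $L$, the integral of $(\|D\|/|D|)^{3/2}$ over any box is at most $C_*$.
\end{lemma}

\begin{proof}
Take a sequence of parameters with $L\to\infty$ and a sequence of boxes. Translate the boxes to the origin, normalize $D$, and pass to a nonzero limit $D_\infty$. It suffices to show that $dD_\infty\neq0$ on the zero set of $D_\infty$ in $(\C^*)^2$.

If the boxes stay bounded, then $D_\infty$ is constant. Otherwise, the normalized translates of $P$ and $Q$ converge to monomials or to binomials supported on edges of their Newton polygons. Thus $D_\infty=c_0+c_1R$, where $R$ is the product of these two limits. The polynomial $R$ is homogeneous of positive degree for the weight given by the limiting direction of the boxes. If $c_0\neq0$, Euler's identity gives the claim.

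Suppose that $c_0=0$. Both factors of $R$ are binomials only in the directions $\pm(1,-1)$. Before translation, their zero sets are then $xy=-1$ and $xy=-e^{-i(\theta_1+\theta_2)}$. These are disjoint because $2\leq\theta_1+\theta_2\leq4$.
\end{proof}

By \eqref{eq:sizeD} and Lemma~\ref{lem:D}, the integral of $1/|D|$ over a box is bounded, and decays exponentially with the distance from the box to $L\Delta$. Hence $\Omega$ is square integrable. It generates the dualizing sheaf of the double cover of $\PP^1\times\PP^1$ branched along the $(4,4)$-divisor of $x^2y^2D$. Square integrability implies that this divisor is reduced and that the cover has only rational double points. Its minimal resolution $X$ is therefore a projective K3 surface. Birational self-maps of a K3 surface are automorphisms. Each of the three involutions changes the sign of $\Omega$, so $T^*\Omega=\Omega$.

Let $S$ be the sphere obtained by gluing two copies of $\Delta$ along their boundaries. We call them the upper and lower \emph{sheets}, and give them the signs $\varsigma=1$ and $\varsigma=-1$. Over compact subsets of the interior of $\Delta$, we have $D\to1$. There $X$ has two corresponding sheets, on which
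\begin{equation}\label{eq:sheets}
z^{-1}=-\frac{2e^{-L/2}P}{1+\sqrt D}\quad(\varsigma=1),
\qquad
z=-\frac{2e^{-L/2}Q}{1+\sqrt D}\quad(\varsigma=-1).
\end{equation}
Let $\pi(p)\in S$ be the point given by $\re\xi(p)$ and the sheet of $p$. The estimates above show that $\pi$ is defined on a set of volume $1-o(1)$, and that $\pi_*\vol$ converges to normalized area on $S$.

The imaginary periods of $\xi$ are $2\pi/L$. To compute volumes of sets described in the coordinates $\xi$, we pull back by $(x,y)\mapsto(x^{\lceil L\rceil},y^{\lceil L\rceil})$ and normalize the measure. We call this the \emph{unfolded cover}. Its imaginary periods lie in $[2\pi,4\pi]$. Over compact subsets of the open sheets, its volume has a density in $\xi$ that converges to a positive constant.

\subsection{The Herman rings}
We use Herman's normal form \cite[Annex, Theorem~2.2]{Herman}, as formulated in \cite[Section~2]{Cao}. Let $R_\alpha$ be a Diophantine rotation of the real two-torus. There is a $C^q$-neighborhood of $R_\alpha$ among real-analytic diffeomorphisms, for some $q$, and a continuous map $\vartheta$ from it to $\R^2$, such that
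\[
g=R_{\vartheta(g)}\circ\psi_g\circ R_\alpha\circ\psi_g^{-1},
\qquad \vartheta(R_{\alpha'})=\alpha'-\alpha .
\]
Here $\psi_g$ is a real-analytic diffeomorphism. The next proof is Cao's degree argument \cite[Section~4]{Cao}, applied to our family.

\begin{proposition}\label{prop:ring}
For all sufficiently small $t$ and large $L$, there is $\theta\in[1,2]^2$ for which $T$ has a Herman ring with a Diophantine rotation vector.
\end{proposition}

\begin{proof}
The product of the roots of \eqref{eq:surface} in $y$ gives
\begin{equation}\label{eq:vieta}
y\circ\sigma_y=\frac1y\cdot\frac{(1+t/x)z+e^{-i\theta_2}z^{-1}}{(1+tx)z+e^{i\theta_2}z^{-1}} .
\end{equation}
There is a symmetric formula for $\sigma_x$. On $|x|=|y|=1$, the functions $P$ and $Q$ are real. By \eqref{eq:sheets}, so is $z$, which is large on the upper sheet and small on the lower one. Hence $\sigma_x$ and $\sigma_y$ preserve each of the two tori over $|x|=|y|=1$, and $\sigma_z$ exchanges them.

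These restrictions depend real-analytically on $(t,e^{-L},\theta)$ near $t=e^{-L}=0$. At $t=e^{-L}=0$, the involution $\sigma_y$ acts by $y\mapsto1/y$ on the upper torus and by $y\mapsto e^{-2i\theta_2}/y$ on the lower one. So $T$ acts on the upper torus as the rotation with vector
\[
\nu(\theta)=\bigl((m^2+m^4)\theta_1,\ (m+m^3)\theta_2\bigr).
\]
Choose $\theta^0\in(1,2)^2$ with $\alpha=\nu(\theta^0)$ Diophantine. The map $\theta\mapsto\vartheta(T)$ then equals $\nu(\theta)-\alpha$, which has degree one at zero on a small disk about $\theta^0$. It therefore still has a zero when $t$ and $e^{-L}$ are small. At this zero, $T$ is real-analytically conjugate to $R_\alpha$ on the torus. The torus is maximally totally real, so the conjugacy extends holomorphically to a product of two annuli \cite[Proposition~1.2]{Moncet}.
\end{proof}

\section{The tropical model}\label{sec:tropical}

This section describes the limit map, shows that its templates distinguish the two directions of time, and compares it with $T$.

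\subsection{Piecewise linear twists}\label{sec:twists}
Put $c=\log|z|/L$. By \eqref{eq:sheets}, we may identify $S$ with the boundary of the polytope
\[
\Pi=\{(a,b,c):\ Q^{\tr}-\tfrac12\leq c\leq\tfrac12-P^{\tr}\}.
\]
Away from finitely many segments in $S$, one term dominates exponentially in each of $P$, $Q$, $D$, and the numerator and denominator of \eqref{eq:vieta}. For the last two, note that ties occur on planes through the origin, which contain no face of $\Pi$. Over compact subsets of the complement of these segments, $\sigma_y$ is therefore exponentially close to a locally affine map of $\xi$. Its real part converges to the map that reflects each chord of $\Pi$ parallel to the $b$-axis about its midpoint. The same holds for $\sigma_x$ and the $a$-axis, while $\sigma_z$ exchanges the sheets.

Let $T_{\tr}\colon S\to S$ be the word \eqref{eq:word} in these limits. Let $\Gamma\subset S$ be a finite union of segments containing $\partial\Delta$, the exceptional segments above, and their preimages under all initial parts of the word.

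We compute the limit of $g_1$. The fiber of $\Delta$ over $a\in(-\frac12,\frac12)$ is an interval $[b_-(a),b_+(a)]$. The fiber of $S$ is a circle with coordinate $u=\varsigma(b-b_-(a))$ and length
\[
\ell(a)=2(b_+-b_-)=\min\{2-|a|,\ 3-4|a|\}\in[1,2].
\]
The corresponding slice of $\Pi$ has edges of slopes $0$ and $\pm1$. So the limit of $\sigma_y$ is an isometric reflection of this circle. It fixes the midpoint of the top edge, where $b=-a/2$. Since $\sigma_z$ acts by $u\mapsto-u$, the limit of $g_1^k$ is
\[
(a,u)\longmapsto(a,\ u+k\varphi(a)\bmod\ell(a)),
\qquad \varphi(a)=\operatorname{sgn}(a)(1-|a|).
\]
Off the \emph{corner lines} $a\in\{0,\pm\frac13\}$, we have $|\varphi'\ell-\varphi\ell'|=1$ and $|\ell'|\in\{1,4\}$.

Mark the image point by a tilde. Let $j$ be the integer with $\tilde u=u+k\varphi-j\ell\in(-\ell/2,\ell/2)$. Since $j=k\varphi/\ell+O(1)$, differentiation gives
\begin{equation}\label{eq:shear}
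\tilde\varsigma\,d\tilde b=\varsigma\,db+J\,da,
\qquad
J=k\varphi'-j\ell'+(\tilde\varsigma-\varsigma)b_-'=\pm\frac k\ell+O(1).
\end{equation}
The formulas for $g_2$ are obtained by exchanging $a$ and $b$. In particular, $T_{\tr}$ preserves area.

Put $\chi=10\log m$. Call $\{|v_2|\leq|v_1|\}\subset\C^2$ the \emph{horizontal cone}, and $\{|v_1|\leq|v_2|\}$ the \emph{vertical cone}. For large $m$, \eqref{eq:shear} gives an absolute constant $C_0$ such that $M=DT_{\tr}$, and every matrix sufficiently close to it, has the following property.
\begin{itemize}
\item[(H)] We have $\|M\|\leq e^{\chi+C_0}$. The matrix $M$ maps the horizontal cone into $\{|v_2|\leq|v_1|/100\}$ and expands its vectors by at least $e^{\chi-C_0}$. The matrix $M^{-1}$ acts in the same way on the vertical cone.
\end{itemize}
Thus $T_{\tr}$ has real stable and unstable lines $E^s$ and $E^u$ almost everywhere, and its mean exponent is $\lambda_{\tr}=\chi+O(1)$. Just before each of the four twists, the stable line makes an angle $O(1/m)$ with the fibers of that twist.

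The next lemma is a growth lemma of the type used for billiards \cite{ChernovMarkarian}. Let $I$ be a segment in an open sheet, directed in the horizontal cone and parametrized by $a$. Apply the twists one at a time, with exponents $k_0,k_1,\ldots=m,m^2,m^3,m^4,m,\ldots$. At each stage, cut the image where it meets $\partial\Delta$ or a corner line of the next twist. After $i$ twists, $I$ is divided into intervals, the \emph{pieces of generation $i$}. Each is mapped affinely onto a segment. We measure lengths on this segment by the coordinate that the next twist preserves. Let $\alpha_i(\cdot)$ be the expansion factor, and let $r_i(\cdot)$ be the distance from the image of a point to the ends of its segment.

\begin{lemma}\label{lem:growth}
Let $m$ be large. For every $r>0$, the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $\limsup_{i\to\infty}|\{r_i<r\}|\leq Cr|I|$.
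\item If $A\subset S$ is $T_{\tr}$-invariant, then $|A\cap\{\dist(\cdot,\Gamma)<r\}|\leq C_*r|A|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z_i$ be the sum of $1/\alpha_i$ over the pieces of generation $i$. A piece $I'$ splits into at most $C(1+k_i\alpha_i|I'|)$ pieces, on each of which $\alpha_{i+1}\geq k_i\alpha_i/C$. Hence $Z_{i+1}\leq CZ_i/m+C|I|$, so $\limsup Z_i\leq C|I|$. Part (i) follows from $|\{r_i<r\}|\leq2rZ_i$.

Let $U$ be the $r$-neighborhood of a line directed in the vertical cone. For $n\geq1$, the segments of $T_{\tr}^n(I)$ are uniformly transverse to this line. So $|I\cap T_{\tr}^{-n}U|\leq CrZ_{4n}$. Integrating over horizontal segments and approximating in $L^1$ gives
\[
\limsup_{n\to\infty}|A\cap T_{\tr}^{-n}U|\leq Cr|A|
\]
for every measurable $A$. If $A$ is invariant, the left side is $|A\cap U|$. For lines in the horizontal cone, use $T_{\tr}^{-1}$ instead.
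\end{proof}

\subsection{Templates and time reversal}\label{sec:templates}
A \emph{framed curve} is a holomorphic immersion $\phi(\zeta)$ with a holomorphic vector field $N$ along it such that $\Omega(\phi',N)=1$. The \emph{slope} of the line spanned by $N+\tau\phi'$ is $\tau$. Slopes are preserved by maps that preserve $\Omega$. Replacing $N$ by $N+h\phi'$ subtracts $h$ from all slopes. Rescaling the parameter by $\zeta\mapsto\zeta_0+r\zeta$ replaces a slope function $\tau$ by
\begin{equation}\label{eq:zoom}
\tau_{\zeta_0,r}(\zeta)=r^{-2}\tau(\zeta_0+r\zeta).
\end{equation}

In the tropical model, take $\Omega=\pm d\xi_1\wedge d\xi_2$, a constant field $N$, and $\phi(\zeta)=\xi_0+\gamma\zeta v$, with $\gamma\in\C^*$ and $v\in\R^2$. Assume that $\re\phi$ lies in an open sheet. If $v$ is in the horizontal cone, the slope of $E^s(\re\phi(\zeta))\otimes\C$ is a \emph{forward template}. If $v$ is in the vertical cone, the slope of $E^u(\re\phi(\zeta))\otimes\C$ is a \emph{backward template}. Both are defined almost everywhere.

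\begin{proposition}[Templates are not reversible]\label{prop:templates}
Let $m$ be large. Let $\tau^+$ be a forward template and $\tau^-$ a backward template on the same disk. Then $\tau^+-\tau^-$ does not agree with a quadratic on any set of positive area.
\end{proposition}

\begin{proof}
For a measurable function $f$ on the unit disk, let $[f]$ be the infimum of all $\kappa$ such that $f$ is within $\kappa$ of some quadratic outside a set of area $\kappa$. This is the distance to the space of quadratics for convergence in measure. It vanishes only on quadratics.

\smallskip
\noindent\textbf{Step 1: the structure of one template.}
Let $\tau$ be a forward template. Call generation $i$ \emph{good} at $\zeta_0$ if $r_i\geq m^{-1/10}$ at the corresponding point of the segment. Include the factor $|\gamma v_1|$ in $\alpha_i$, and put $s_i=\log_m\alpha_i$. Then
\begin{equation}\label{eq:gaps}
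s_{i+1}-s_i=\log_mk_i+O(1/\log m).
\end{equation}
We claim that there is an absolute constant $\kappa>0$ such that, for a good generation,
\begin{align}
[\tau_{\zeta_0,m^{-s}}]&<\kappa
&&\text{for all } s\in[s_i+\tfrac15,\ s_{i+1}-\tfrac15],\label{eq:flat}\\
[\tau_{\zeta_0,m^{-s}}]&>2\kappa
&&\text{for some } s=s_{i+1}+O(1/\log m).\label{eq:rough}
\end{align}

By invariance of slopes, we may compute on the image segment of generation $i$. Suppose that the next twist is $g_1^k$, and let the segment have direction $(1,v_2)$. By \eqref{eq:shear}, up to sign and an additive constant, the slope of the stable line is
\[
\frac1{J+\varsigma v_2+O(1/m)} .
\]
On an interval of radius $r\in[1/k,m^{-1/10}]$ about our point, $J$ varies by $O(kr)$. So the slope varies by $O(r/k)$. After the normalization \eqref{eq:zoom}, it varies by $O(1/(kr))$. This proves \eqref{eq:flat} for large $m$.

Now take $r=10/k$. Up to the same ambiguities, the normalized slope is
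\[
\frac{\ell^2}{100}(J-J_0)+O(1/m),
\]
where $\ell$ and $J_0$ are the values at the center. The integer $j$ in \eqref{eq:shear} changes by one each time the normalized parameter advances by $\ell^2/10+O(1/m)$. The main term is therefore a bounded staircase with steps of length $\ell^2/20+O(1/m)$. Over two steps it changes by $\ell^2|\ell'|/100\geq1/100$. As functions of $\re\zeta$, these staircases lie in a compact family that contains no quadratic. This determines $\kappa$ and proves \eqref{eq:rough}.

The same statements hold for backward templates, with exponents $m^4,m^3,m^2,m,m^4,\ldots$.

\smallskip
\noindent\textbf{Step 2: comparison of the two orders.}
Suppose that $\tau^+-\tau^-$ is quadratic on a set $E$ of positive area. After shrinking the disk, $E$ fills at least half of it. By Lemma~\ref{lem:growth}(i) and Fatou's lemma, $E$ has a density point $\zeta_0$ with the following property. For arbitrarily large $n$, at most $Cm^{-1/10}n$ of the generations $i\leq n$ fail to be good for one of the two templates. Since $\zeta_0$ is a density point,
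\begin{equation}\label{eq:same}
[\tau^+_{\zeta_0,r}]-[\tau^-_{\zeta_0,r}]\longrightarrow0\qquad\text{as } r\to0 .
\end{equation}

Three consecutive good forward generations with exponents $m^4,m,m^2$ give three values of $s$ satisfying \eqref{eq:rough}. Their successive gaps are $1$ and $2$, up to $O(1/\log m)$. Each such triple meets the intervals $[s_i,s_{i+1}]$ of boundedly many backward generations, and conversely. For large $m$, there are therefore arbitrarily deep triples for which all these backward generations are good.

By \eqref{eq:flat} and \eqref{eq:same}, each of the three values is then within $1/5$ of one of the backward numbers $s_i$. By \eqref{eq:gaps}, the backward gaps are close to $4,3,2,1,4,3,\ldots$. The first two values must correspond to a gap $1$. The next backward gap is $4$, so the third value has no partner. This is a contradiction.
\end{proof}

\subsection{Approximation by the tropical model}\label{sec:weight}
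On the open set where $D\neq0$ and $x,y\in\C^*$, we use the norm
\[
|v|^2=|D|^{-1/2}\bigl(|d\xi_1(v)|^2+|d\xi_2(v)|^2\bigr).
\]
Then $|\det DT|=1$. The \emph{chart at $p$} is the local parametrization inverse to $|D(p)|^{-1/4}(\xi-\xi(p))$. It may wrap around the imaginary directions. We discard the null set of orbits that leave this open set.

\begin{proposition}\label{prop:weight}
There are integrable functions $W\geq1$ on the surfaces $X$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item\textup{\textbf{Local bounds.}} The charts at $p$ and $T(p)$ are defined on balls of radius $e^{-W(p)}$, where $|D|$ varies by a factor at most two. In these charts, $T$ and $T^{-1}$ are holomorphic on the balls of radius $e^{-2W(p)}$, with first and second derivatives at most $e^{W(p)}$.
\item\textup{\textbf{Uniform integrability.}} We have $\lim_{s\to\infty}\limsup_{L\to\infty}\int_{W>s}W\,d\vol=0$.
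\item\textup{\textbf{Convergence.}} If $\pi(p)$ is at distance $\rho\geq L^{-1/2}$ from $\Gamma$, then $W(p)=\log(C_*/\rho)$. At all other points, $W\geq\log L$. On each set $\{W\leq s\}$, the following limits are uniform as $L\to\infty$: the distance from $\pi(Tp)$ to $T_{\tr}(\pi p)$ tends to zero, the local maps in \textup{(i)} tend to the linear maps $(DT_{\tr})^{\pm1}$, and $\Omega$ tends to $\pm d\xi_1\wedge d\xi_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
At distance $\rho\geq L^{-1/2}$ from $\Gamma$, the dominant terms in Section~\ref{sec:twists} dominate by a factor $e^{c_*\sqrt L}$. So (i) and (iii) hold there with the stated value of $W$. The set $Y$ of remaining points has volume at most $C_*L^{-1/2}$.

Let $h$ be one of the four functions $x\circ T^{\pm1}$, $y\circ T^{\pm1}$. It satisfies an equation $R_2h^2+R_1h+R_0=0$, where the $R_i(x,y)$ are polynomials of degree at most $C_*$ and $R_0R_2\neq0$. Let $q$ be the minimum of $1$ and the ratios $|R|/\|R\|$, where $R$ runs over $D$ and all nonzero $R_i$.

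On the ball of radius $c_*q(p)$ about $p$ in the coordinates $(\log x,\log y)$, each $|R|$ varies by a factor at most two. Hence $h$ is holomorphic and nonzero there. Moreover, $|h|$ is within a bounded factor of one of the values of $|R_1/R_2|$, $|R_0/R_1|$, $|R_0/R_2|^{1/2}$ at $p$. By continuity, $\log|h|$ has bounded oscillation on the ball. On the half ball, the first two derivatives of $\log h$ are thus at most $C_*q^{-2}$. So (i) holds on $Y$ with
\[
W=C_*(W_0+W_0\circ T),\qquad W_0=\log L+\log(1/q)+\bigl|\log|D|\bigr| .
\]
By \eqref{eq:sizeD}, \eqref{eq:remez}, Lemma~\ref{lem:D}, and H\"older's inequality on each box,
\begin{equation}\label{eq:W0}
\int W_0^2\,d\vol\leq C_*(\log L)^2 .
\end{equation}
Therefore $\int_YW\,d\vol\leq C_*L^{-1/4}\log L\to0$. Since $\log(1/\rho)$ is integrable on $S$, this proves (ii).
\end{proof}

\section{Local estimates along orbits}\label{sec:local}

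The estimates in this section are finite-time versions of standard constructions in Pesin theory. We state them for $T$. They hold equally for $T^{-1}$.

Put $\eta=10^{-4}\chi$, and let $K\geq e^\chi$. A point $p$ is \emph{$K$-tame} if
\[
W(p_j)\leq\eta|j|+\log K\qquad\text{for all } j\in\Z .
\]
Let $\mathcal Z_K$ be the set of points that are not $K$-tame. Its volume is at most $\sum_j\vol\{W>\eta|j|+\log K\}$. So Proposition~\ref{prop:weight}(ii) gives
\begin{equation}\label{eq:tame}
\lim_{K\to\infty}\limsup_{L\to\infty}\int_{\mathcal Z_K}(\chi+W)\,d\vol=0 .
\end{equation}

For $n\in\Z$, let $\Lambda_n(p)=\log\|D_pT^n\|$, and let $e_n(p)$ be a most contracted line of $D_pT^n$. Along a fixed orbit, write $M_j=D_{p_j}T$, $M_{i,j}=M_{j-1}\cdots M_i$, and $A_j=\|M_{0,j}\|$. For a vector $v$, write $v_j=M_{0,j}v$. All determinants have modulus one, so each matrix has the same norm as its inverse. We have
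\begin{gather}
|v_j|\geq A_j|v|\sin\angle(v,e_j),\qquad
\sin\angle(e_j,e_{j+1})\leq\|M_j\|^2A_j^{-2},\label{eq:angle}\\
\|M_{i,j}\|\leq C|v_i||v_j|\sum_{k=i}^{j}\|M_k\|^2|v_k|^{-2}.\label{eq:triangular}
\end{gather}
The second inequality follows from the first, applied to $v\in e_{j+1}$. For the third, use orthonormal bases whose first vectors are parallel to the $v_k$, and multiply the resulting triangular matrices.

We call $p$ \emph{$(K,n)$-regular} if it is $K$-tame and $|\Lambda_j(p)-\chi j|\leq\eta j$ for $0\leq j\leq n$. Its \emph{Bowen ball} $B_n(p,\delta)$ is the set of $\xi$ in the chart at $p$ whose successive images $\xi_j$ under the local maps satisfy $|\xi_j|\leq\delta e^{-\chi j/10}$ for $0\leq j\leq n$.

\begin{lemma}[Distortion]\label{lem:distortion}
Let $p$ be $(K,n)$-regular, and let $0\leq j\leq n$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $\angle(e_j,e_n)\leq K^Ce^{-(2\chi-4\eta)j}$. A unit vector $v\in e_n$ satisfies $\bigl|\log|v_j|+\chi j\bigr|\leq5\eta j+C\log K$.
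\item Let $\delta\leq K^{-C}$ and $\xi,\xi'\in B_n(p,\delta)$. Then $\xi_j-\xi_j'=M'(\xi-\xi')$, where $\|M'-M_{0,j}\|\leq K^C\delta A_j$. The derivative of $\xi\mapsto\xi_j$ satisfies the same bound.
\end{enumerate}
\end{lemma}

\begin{proof}
Summing \eqref{eq:angle} gives the angle bound. The rest of (i) follows from $A_j^{-1}\leq|v_j|\leq A_j^{-1}+A_j\angle(e_j,e_n)$.

Now let $v$ be a unit vector orthogonal to $e_n$. Either $\angle(e_j,e_n)\leq\pi/4$, or $A_j\leq K^C$. In both cases $|v_j|\geq K^{-C}A_j$. Hence \eqref{eq:triangular} gives $\|M_{i,j}\|\leq K^Ce^{6\eta i}A_j/A_i$. Let $M_i'$ be the mean derivative of the local map on the segment $[\xi_i',\xi_i]$. Then $\|M_i'-M_i\|\leq K\delta e^{(\eta-\chi/10)i}$, and
\[
M'_{0,j}-M_{0,j}=\sum_{i<j}M_{i+1,j}(M_i'-M_i)M'_{0,i}.
\]
If $\|M'_{0,i}\|\leq2A_i$ for $i<j$, the sum is at most $K^C\delta A_j\leq A_j$. Induction proves (ii).
\end{proof}

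A curve in a chart has a \emph{normal frame}, namely the frame proportional to a constant vector orthogonal to its tangent at the center.

\begin{lemma}[Straight disks stay straight]\label{lem:disk}
Let $p$ be $K$-tame. Let $v$ be a unit vector such that
\[
\bigl|\log|v_j|+\chi j\bigr|\leq5\eta j+\log K\qquad\text{for } 0\leq j\leq n .
\]
Pull back the curve $\zeta\mapsto\zeta v_n$ and its normal frame from $p_n$ to $p_j$, and call the resulting curve $\phi_j$. On the disk $|\zeta|\leq K^{-C}$, the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $|\phi_j(\zeta)-\zeta v_j|\leq|\zeta||v_j|/100$ for $0\leq j\leq n$.
\item Write the pulled-back frame at $p$ as $N_0+h\phi_0'$, with $N_0$ normal. For fixed $K$, both $\phi_0(\zeta)-\zeta v$ and $h'''$ tend to zero as $L\to\infty$, uniformly in $p$, $v$, and $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:triangular}, we have $\|M_{j,i}\|\leq K^Ce^{\chi(i-j)+22\eta i}$ for $j\leq i\leq n$. Put $R_j=K^{-C_1}e^{0.9\chi j}$, with $C_1$ large. We prove the bound in (i) on $|\zeta|\leq R_j$ by descending induction. If it holds for all $i>j$, the curves $\phi_i$ stay in the domains of the local maps. Adding up the nonlinear errors gives
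\begin{equation}\label{eq:errors}
|\phi_j(\zeta)-\zeta v_j|\leq\sum_{i>j}\|M_{j,i-1}\|\,CKe^{\eta i}|\zeta|^2|v_i|^2
\leq K^Ce^{-(2\chi-33\eta)j}|\zeta|^2 .
\end{equation}
This closes the induction.

Let $N_j$ be the normal frame of $\phi_j$ on $|\zeta|\leq R_j/2$. Its length is comparable to $1/|v_j|$. The pullback of $N_{j+1}$ is $N_j+h_j\phi_j'$, where $|h_j|\leq K^Ce^{2.1\chi j}$. Cauchy's estimate gives $|h_j'''|\leq K^Ce^{-0.6\chi j}$ on $|\zeta|\leq R_0/4$, and $h=\sum_jh_j$.

For each fixed index, Proposition~\ref{prop:weight}(iii) shows that the corresponding nonlinear error in \eqref{eq:errors} tends to zero. By dominated convergence, $\phi_j-\zeta v_j\to0$ for each fixed $j$. Then $h_j'''\to0$ for each $j$, and dominated convergence again gives $h'''\to0$.
\end{proof}

\section{Two volume estimates}\label{sec:volume}

We now fix a small absolute constant $\epsilon\leq10^{-5}$. Its value is determined in Step~1 of the next proof. We then fix $m$ so large that Section~\ref{sec:tropical} applies and $C_0+1\leq\epsilon\chi/100$. A point $p$ is \emph{hyperbolic} if $D_pT$ satisfies (H). For fixed $K$ and large $L$, all $K$-tame points are hyperbolic.

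\subsection{Long cancellations are rare}
Let $\mathcal M_n(K)$ be the set of $K$-tame points $p$ such that
\begin{equation}\label{eq:mirror}
\Lambda_{\pm n}(p)\geq(1-\epsilon)\chi n,\qquad
\angle(e_n,e_{-n})\leq e^{-\chi n},\qquad
\sum_{\substack{|j|\leq n\\ p_j\in\mathcal Z_K}}(\chi+W(p_j))\leq\epsilon\chi n .
\end{equation}
At these points, the past and the future both expand strongly, but they contract nearly the same line.

\begin{proposition}\label{prop:mirror}
For every $K$, there is $c_K>0$ such that $\vol\mathcal M_n(K)\leq e^{-c_Kn}$ for all $n$ and $L$ exceeding a bound depending on $K$.
\end{proposition}

\begin{proof}
In the unfolded cover, the $K$-tame points are covered by boundedly many small cubes, on which the density of the volume is bounded. One of the two coordinate directions makes an angle at least $\pi/4$ with $e_n$. By Fubini's theorem, it suffices to consider a straight square $\phi(\zeta)$, $\zeta\in[0,1]^2$, parallel to a coordinate axis. We must bound the area of the set $\mathcal M$ of parameters for which $\phi(\zeta)\in\mathcal M_n(K)$ and $\angle(\phi',e_n)\geq\pi/4$. We may assume $|\phi'|\leq1$.

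Give $\phi$ its normal frame, and put $v_j(\zeta)=DT^j\phi'(\zeta)$. Let $\tau_j(\zeta)$ be the slope of the line whose image under $DT^j$ is orthogonal to $v_j$. The image of $N+\tau_j\phi'$ has length $1/|v_j|$. It follows that
\begin{equation}\label{eq:tail}
|\tau_{j+1}-\tau_j|\leq\|M_j\|^2|v_j|^{-2}.
\end{equation}
On $\mathcal M$, the same length formula and \eqref{eq:angle} show that the lines defining $\tau_{\pm n}$ are exponentially close to $e_{\pm n}$. Thus \eqref{eq:mirror} gives, for large $n$,
\begin{equation}\label{eq:match}
|\tau_n-\tau_{-n}|\leq e^{-\chi n/2}\qquad\text{on }\mathcal M .
\end{equation}

\smallskip
\noindent\textbf{Step 1: most scales are good.}
Fix $\zeta\in\mathcal M$, and put $d_j=\log(|v_{j+1}|/|v_j|)$. We have $d_j\leq(1+\epsilon)\chi$ at tame points and $d_j\leq W(p_j)$ elsewhere. Also, $\sum_{j<n}d_j\geq(1-2\epsilon)\chi n$ for large $n$. Hence
\begin{equation}\label{eq:L1}
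\sum_{0\leq j<n}|d_j-\chi|\leq C\epsilon\chi n .
\end{equation}
By the discrete Hardy--Littlewood inequality, all but $C\epsilon n$ times $j\in[0,n]$ have the following property: the point $p_j$ is $K$-tame, and
\begin{equation}\label{eq:pliss}
\bigl|\log(|v_i|/|v_j|)-\chi(i-j)\bigr|\leq\eta|i-j|\qquad\text{for } 0\leq i\leq n .
\end{equation}

For an integer $1\leq s\leq s_1=\lfloor\chi n/4\rfloor$, let $j(s,\zeta)$ be the first time at which $|v_j|\geq2^s$. By \eqref{eq:L1}, it is at most $n/2$. Call $s$ \emph{good} for $\zeta$ if $j(s,\zeta)$ has the property above, and the same holds in backward time. A time $j$ accounts for at most $1+2\max\{d_{j-1},0\}$ values of $s$. So at most $C\epsilon\chi n$ scales are not good. We choose $\epsilon$ so that this is at most $s_1/5$. Let $\mathcal M^s\subset\mathcal M$ be the set where $s$ is good.

\smallskip
\noindent\textbf{Step 2: good scales have holes.}
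We claim that there is an integer $q$ with the following property. If $L\geq q$ and $q\leq s\leq s_1$, then in each dyadic square of side $2^{-s}$, the set $\mathcal M^s$ meets at most half of the subsquares of side $2^{-s-q}$.

Otherwise, take counterexamples with $q\to\infty$ and rescale their squares to unit size. A subsequence of the rescaled sets $\mathcal M^s$ has a Hausdorff limit $E$. Every neighborhood of $E$ has area at least $1/2$, so $E$ does too. Choose $\zeta_\infty\in E$ such that each of its neighborhoods meets $E$ in positive area. Choose points $\zeta_0\in\mathcal M^s$ whose rescalings tend to $\zeta_\infty$, and put $j=j(s,\zeta_0)$. By \eqref{eq:pliss}, we have $2^s\leq|v_j(\zeta_0)|\leq e^{2\chi}2^s$ and $j\to\infty$.

Apply Lemma~\ref{lem:disk} to $T^{-1}$, from time $j$ back to time $0$. Pass to a subsequence and ignore imaginary translations. On a fixed neighborhood $U$ of $\zeta_\infty$, the rescaled curves $T^j\circ\phi$ converge to a straight curve. After modification by quadratics, their frames converge to a constant frame. By \eqref{eq:pliss}, the direction of the limit curve is contracted by all backward iterates of $T_{\tr}$. It is therefore $E^u\otimes\C$, so the limit curve carries a forward template $\tau^+$.

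Let $\zeta\in\mathcal M^s$ have its rescaling in $U$. Then $|v_j(\zeta)|$ is within a factor two of $|v_j(\zeta_0)|$. Applying \eqref{eq:pliss} at $\zeta$ gives $|j(s,\zeta)-j|\leq3$. Thus $T^j\phi(\zeta)$ is $Ke^{3\eta}$-tame. By \eqref{eq:tail} and \eqref{eq:pliss},
\[
4^s|\tau_n(\zeta)-\tau_{j+k}(\zeta)|\leq K^Ce^{-\chi k}\qquad\text{for } 0\leq k\leq n-j .
\]
For fixed $k$, the next $k$ derivatives converge to those of $T_{\tr}$. Consequently there are quadratics $Q^+$, depending on the counterexample, such that $4^s\tau_n-Q^+$ converges to $\tau^+$ along every sequence of rescaled points of $\mathcal M^s$ with a limit in $U$.

In the same way, after shrinking $U$, the functions $4^s\tau_{-n}-Q^-$ converge to a backward template $\tau^-$. By \eqref{eq:match}, we have $4^s(\tau_n-\tau_{-n})\to0$. Hence $Q^--Q^+$ converges to $\tau^+-\tau^-$ along these sequences. Convergence at three points forces the quadratics $Q^--Q^+$ to converge. So $\tau^+-\tau^-$ is quadratic on $E\cap U$, contrary to Proposition~\ref{prop:templates}.

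\smallskip
\noindent\textbf{Step 3: exponential decay.}
Let $Y_s$ be the indicator function of the union of the dyadic squares of side $2^{-s-q}$ that meet $\mathcal M^s$. By Step~2, its mean on each square of side $2^{-s}$ is at most $1/2$. By Step~1, we have $\sum_{q\leq s\leq s_1}Y_s\geq0.7s_1$ on $\mathcal M$ for large $n$. Azuma's inequality, applied in each residue class of $s$ modulo $q$, gives $|\mathcal M|\leq q\exp(-s_1/(Cq))$.
\end{proof}

\subsection{A product bound for the past and the future}
For $\gamma>0$ and an integer $H\geq1$, define the \emph{slow sets}
\[
B_H^\pm(\gamma)=\{p:\ \Lambda_{\pm n}(p)<(1-\gamma)\chi n\ \text{ for some } 1\leq n\leq H\}.
\]
From now on, all terms $o(1)$ are uniform in $H$. We first remove a small set on which the tropical approximation starts badly.

\begin{lemma}\label{lem:G}
There are a constant $K_*$, integers $n_0=n_0(L)\to\infty$, and sets $G$ of volume $1-o(1)$ such that every $p\in G$ has the following properties.
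\begin{enumerate}[label=\textup{(G\arabic*)}]
\item The point $p_j$ is hyperbolic for $|j|\leq2n_0^2$.
\item We have $W(p_j)\leq\epsilon\chi|j|/100$ for $|j|\geq n_0$.
\item We have $\Lambda_{\pm n}(p)\leq(1+\epsilon)\chi n$ for all $n\geq1$.
\item At least half of the points $p_i$, $0\leq i<n_0$, are $K_*$-tame.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to show that the volume of the set where a condition fails tends to zero when first $L\to\infty$ and then $n_0\to\infty$. For (G1) and (G2), this follows from Proposition~\ref{prop:weight}. For (G3), apply \eqref{eq:maximal} to the restriction of $W$ to the non-hyperbolic points.

For (G4), let $B\subset S$ be the set of points $p$ such that
\[
\log\bigl(C_*/\dist(T_{\tr}^jp,\Gamma)\bigr)>\eta|j|+\log K_*-1
\qquad\text{for some } j\in\Z,
\]
with $C_*$ as in Proposition~\ref{prop:weight}(iii). By Lemma~\ref{lem:growth}(ii), we can fix $K_*$ so that $|A\cap B|\leq|A|/4$ for every invariant set $A$. Almost every tropical orbit then visits $B$ with frequency at most $1/4$. For large $n_0$, most orbits visit it at most $n_0/2$ times during $[0,n_0)$. At the other times $i$, Proposition~\ref{prop:weight}(iii) gives the required bound for $W(p_{i+j})$ when $|j|\leq n_0^2$, outside a set of volume $o(1)$. Condition (G2) gives it for larger $|j|$.
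\end{proof}

Along a run of hyperbolic points, (H) gives $|\Lambda_j-\chi j|\leq C_0j$. It also shows that $e_j$ is within $1/20$ of the vertical axis, and that $e_{-j}$ is within $1/20$ of the horizontal axis.

\begin{proposition}\label{prop:product}
We have
\[
\vol\bigl(B_H^+(\epsilon/4)\cap B_H^-(\epsilon/4)\bigr)
\leq C_*\vol B_H^+(\epsilon/8)\,\vol B_H^-(\epsilon/8)+o(1).
\]
\end{proposition}

\begin{proof}
Let $E$ be the set on the left. Let $E'$ be the set of $K_*$-tame points $p_i$ with $p\in E\cap G$ and $0\leq i<n_0$. By (G4) and invariance of volume, $\vol(E\cap G)\leq2\vol E'$. We cover $E'$ by two transverse families of thin tubes in the unfolded cover.

\smallskip
\noindent\textbf{Step 1: tubes consist of slow points.}
Let $p'=p_i\in E'$. Let $n^+$ be the first time at which $\Lambda_n(p)<(1-\epsilon/4)\chi n$, and put $n=n^+-i$. By (G1), we have $n^+>2n_0^2$ and $|\Lambda_j(p')-\Lambda_{i+j}(p)|\leq2\chi n_0$.

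For large $L$, the point $p'$ is $(K_*,n)$-regular. Indeed, use (G1) for $j\leq n_0^2$. For larger $j$, use (G3) and the minimality of $n^+$, with (G2) for the last step. By Lemma~\ref{lem:distortion}(i), all the lines $e_j(p')$ with $1\leq j\leq n$ are within $1/10$ of the vertical axis.

Fix $\delta>0$ small in terms of $K_*$, and put $V=B_n(p',\delta)$ and $5V=B_n(p',5\delta)$. By Lemma~\ref{lem:distortion}(ii), every point of $V$ satisfies
\[
\Lambda_n\leq\Lambda_{n^+}(p)+2\chi n_0+C<(1-\epsilon/8)\chi n .
\]
Hence $V\subset B_H^+(\epsilon/8)$. For the backward direction, the same argument applies to the slow time $n^-$ of $p$ and the horizon $\min\{n^-+i,H\}$ at $p'$. This horizon differs from $n^-+i$ by less than $n_0$ steps. Conditions (G1) and (G2) do not bound the total cost of those steps, so we use the horizon $n^-+i$ itself. The resulting tube $V'$ satisfies
\[
V'\subset\{q:\ \Lambda_{-k}(q)<(1-\epsilon/5)\chi k\ \text{ for some } n_0^2\leq k\leq H+n_0\}.
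\]
Let $G'$ be the set of points $q$ with $W(q_{-k})\leq\epsilon\chi k/(100n_0)$ for all $k\geq n_0^2/2$. Its complement has volume $o(1)$: the sum of the exceptional volumes is at most $C_*n_0\int_{W>c_*n_0}W$, which tends to zero if $n_0$ grows slowly enough, by the logarithmic formula for $W$ and the bound on $\int_YW$ in Proposition~\ref{prop:weight}. On $G'$, removing the last $n_0$ steps changes $\Lambda_{-k}$ by at most $\epsilon\chi k/100$. Thus $V'\subset B_H^-(\epsilon/8)\cup(X\setminus G')$.

\smallskip
\noindent\textbf{Step 2: the shape of a tube.}
Put $\rho=\min_{1\leq j\leq n}e^{-\chi j/10}/A_j$. By Lemma~\ref{lem:distortion}(i) and Lemma~\ref{lem:disk}(i), the ball $B_n(p',\delta/2)$ contains a nearly straight disk of radius $c_*$. By Lemma~\ref{lem:distortion}(ii), the tube $V$ contains the $\delta\rho/4$-neighborhood of this disk. Therefore $\vol V\geq c_*\rho^2$.

Let $d=(d_1,d_2)$ be the difference of two points of $5V$. Apply Lemma~\ref{lem:distortion}(ii) at a time $j$ realizing $\rho$. Since $e_j$ is nearly vertical and $\delta$ is small, we get
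\[
|d_1|\leq\rho+|d|/4 .
\]
For a backward tube $V'$ of width $\rho'$, we similarly get $|d_2|\leq\rho'+|d|/4$. Suppose that $\rho\leq\rho'$. Then $5V\cap5V'$ has diameter at most $4\rho'$, and its horizontal slices have diameter at most $2\rho$. The other case is symmetric. Thus
\begin{equation}\label{eq:cross}
\vol(5V\cap5V')\leq C_*\vol V\,\vol V' .
\end{equation}

\smallskip
\noindent\textbf{Step 3: covering.}
Choose a maximal disjoint family of forward tubes, in order of increasing $n$. The tube at any point of $E'$ meets a chosen tube $V$ whose time is no larger. By the triangle inequality in the charts, that point belongs to $5V$. Do the same for the backward tubes. Summing \eqref{eq:cross} over the chosen pairs and using Step~1 proves the proposition.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

The central point is that almost all of the volume never becomes slow.

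\begin{theorem}\label{thm:never}
Let $\beta_H=\vol B_H^+(\epsilon)+\vol B_H^-(\epsilon)$. Then $\sup_H\beta_H\to0$ as $L\to\infty$.
\end{theorem}

\begin{proof}
We give the estimates in forward time. The backward estimates are the same.

\smallskip
\noindent\textbf{Step 1: changing the threshold.}
Suppose that $p_1\in G\setminus B_H^+(\epsilon)$. By (G1), (G2), and \eqref{eq:angle}, the lines $e_n(p_1)$ with $1\leq n\leq H$ are within $1/10$ of the vertical axis. The point $p$ is hyperbolic. Following a horizontal vector at $p$ gives
\begin{equation}\label{eq:increment}
\Lambda_{n+1}(p)-\Lambda_n(p_1)\geq\chi-C_0-1\qquad\text{for } 0\leq n\leq H .
\end{equation}
At any point, the left side is at least $-\log\|D_pT\|$. Define $u(p)$ to be $3\chi+W(p)$ if $p_1\notin G$, to be $3\chi$ if $p_1\in G\cap B_H^+(\epsilon)$, and to be zero otherwise. Telescoping gives
\[
\Lambda_n(p)\geq(1-\epsilon/100)\chi n-\sum_{j<n}u(p_j)\qquad\text{for } n\leq H .
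\]
By \eqref{eq:maximal} and uniform integrability of $W$,
\begin{equation}\label{eq:threshold}
\vol B_H^\pm(\epsilon/8)\leq C\beta_H+o(1).
\end{equation}
Conditions (G1) and (G2) give $G\cap B_{H+1}^\pm(\epsilon)\subset B_H^\pm(\epsilon/8)$. Hence
\begin{equation}\label{eq:step}
\beta_{H+1}\leq C\beta_H+o(1).
\end{equation}
Put $E=B_H^+(\epsilon/4)\cap B_H^-(\epsilon/4)$. Proposition~\ref{prop:product} and \eqref{eq:threshold} give
\begin{equation}\label{eq:E}
\vol E\leq C_*\beta_H^2+o(1).
\end{equation}

\smallskip
\noindent\textbf{Step 2: a slow orbit visits $E$ often or contains a long cancellation.}
Fix $K$, put $\delta=\epsilon^2/100$, and now let
\[
u=3\chi\mathbf 1_{E\cup\mathcal Z_K}+W\mathbf 1_{\mathcal Z_K}.
\]
For large $L$, we have $\log\|DT\|\leq2\chi+u$ everywhere, and $\chi+\log\|DT\|\leq u$ on $E\cup\mathcal Z_K$. By \eqref{eq:maximal}, outside a set of volume $C\int u\,d\vol/\chi$, we have
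\begin{equation}\label{eq:budget}
\sum_{i=0}^nu(p_i)\leq\delta\chi n\qquad\text{for all } n\geq1 .
\end{equation}
Let $p\in G\cap B_H^+(\epsilon)$ satisfy \eqref{eq:budget}. Choose $n\leq H$ with $\Lambda_n(p)<(1-\epsilon)\chi n$. Then $n>n_0$.

Call a time $i\in[0,n]$ \emph{left-fast} if $\Lambda_{-k}(p_i)\geq(1-\epsilon/4)\chi k$ for $0\leq k\leq i$. Call it \emph{right-fast} if $i=n$, or if $p_i$ is $K$-tame and $\Lambda_k(p_i)\geq(1-\epsilon/4)\chi k$ for $0\leq k\leq n-i$. Let $j$ be the first right-fast time, and let $i\leq j$ be the last left-fast time not exceeding $j$. It exists because $0$ is left-fast. At all times strictly between $i$ and $j$, the orbit lies in $E\cup\mathcal Z_K$. By \eqref{eq:budget}, the point $q=p_j$ therefore satisfies
\begin{equation}\label{eq:twosides}
\begin{aligned}
\Lambda_{-k}(q)&\geq(1-\epsilon/4)\chi k-2\delta\chi n&&\text{for } 0\leq k\leq j,\\
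\Lambda_k(q)&\geq(1-\epsilon/4)\chi k&&\text{for } 0\leq k\leq n-j .
\end{aligned}
\end{equation}
It follows that
\begin{equation}\label{eq:loss}
\Lambda_{-j}(q)+\Lambda_{n-j}(q)-\Lambda_n(p)\geq\epsilon\chi n/2 .
\end{equation}
We have $\Lambda_n(p)\geq|\Lambda_{-j}(q)-\Lambda_{n-j}(q)|$. So each of the first two terms in \eqref{eq:loss} is at least $\epsilon\chi n/4$. By \eqref{eq:budget}, both $j$ and $n-j$ are at least $d=\lfloor\epsilon n/10\rfloor$. In particular, $j\neq n$, so $q$ is $K$-tame.

The derivative $D_pT^j$ sends its most expanded line to $e_{-j}(q)$. By \eqref{eq:angle} and \eqref{eq:loss},
\[
\sin\angle\bigl(e_{-j}(q),e_{n-j}(q)\bigr)\leq e^{-\epsilon\chi n/2}\leq e^{-5\chi d}.
\]
For $k\geq d$, the bounds in \eqref{eq:twosides} are at least $(1-\epsilon)\chi k$. Each one-step derivative has norm at most $e^{2\chi+\delta\chi n}$. Summing \eqref{eq:angle} gives $\angle(e_{-d}(q),e_d(q))\leq e^{-\chi d}$. The last condition in \eqref{eq:mirror} follows from \eqref{eq:budget}. Thus $q\in\mathcal M_d(K)$.

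Since $j\leq Cd$, Proposition~\ref{prop:mirror} bounds the volume of all such points $p$ by
\[
\sum_{d\geq\epsilon n_0/11}Cd\,e^{-c_Kd}=o(1).
\]
Now use \eqref{eq:E}, and let $K\to\infty$ in \eqref{eq:tame}. The coefficient of $\vol E$ does not depend on $K$, so we obtain
\begin{equation}\label{eq:quadratic}
\beta_H\leq C_*\beta_H^2+o(1).
\end{equation}

\smallskip
\noindent\textbf{Step 3: induction.}
Let $\omega=\omega(L)\to0$ bound $\beta_1$ and the error terms in \eqref{eq:step} and \eqref{eq:quadratic}. Take $L$ so large that $(2C+1)\omega\leq1/(2C_*)$. If $\beta_H\leq2\omega$, then \eqref{eq:step} gives $\beta_{H+1}\leq1/(2C_*)$. Inequality \eqref{eq:quadratic} then gives $\beta_{H+1}\leq2\omega$. Hence $\beta_H\leq2\omega$ for all $H$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Section~\ref{sec:family} gives the K3 property. A measurable change of norm changes $\Lambda_n/n$ by a term that tends to zero in measure. So the norm of Section~\ref{sec:weight} computes the usual Lyapunov exponent almost everywhere. By Theorem~\ref{thm:never}, we have $\lambda^+\geq(1-\epsilon)\chi\geq9\log m$ on a set of volume $1-o(1)$.

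To compute the limit of the entropy, fix $k\geq1$. Suppose that $p_k\in G$ belongs to none of the sets $B_H^+(\epsilon)$. The argument for \eqref{eq:increment} gives $\Lambda_{k+n}(p)-\Lambda_n(p_k)\geq\Lambda_k(p)-C$ for every $n$. Elsewhere the left side is at least $-\Lambda_k(p)$. Integrating and using uniform integrability, we obtain
\[
\int\Lambda_k\,d\vol-C-o(1)\leq k\int\lambda^+\,d\vol\leq\int\Lambda_k\,d\vol .
\]
By Proposition~\ref{prop:weight}, the integral of $\Lambda_k$ converges to the mean of $\log\|DT_{\tr}^k\|$ on $S$. Let $L\to\infty$ and then $k\to\infty$. Pesin's formula proves (i). Part (ii) is Proposition~\ref{prop:ring}. Since (i) is uniform in $\theta$, the two parts together prove Theorem~\ref{thm:A}.

For (iii), it suffices to prove the first limit in (i) along any sequence of equations that approach \eqref{eq:surface} sufficiently fast as $L\to\infty$. Let $D'$ be the discriminant in $z$ of the perturbed equation, and use it in place of $D$. Over $\max\{|a|,|b|\}\leq1$, all estimates in Sections~\ref{sec:family} and~\ref{sec:weight} are unchanged. It remains to bound the contribution of the complement $U$ to the total mass and to \eqref{eq:W0}.

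Let $\nu$ be a smooth volume on $\PP^1\times\PP^1$. Write Haar measure divided by $|D|$ as $f\nu$, and define $f'$ from $D'$ in the same way. On $U$, we have
\[
\|D\|\geq c_*\max\{|x|^{\pm1},|y|^{\pm1}\}.
\]
By Lemma~\ref{lem:D}, there is an absolute constant $\gamma>0$ such that $f\in L^{1+2\gamma}(\nu)$, with norm on $U$ bounded independently of $L$. The Demailly--Koll\'ar theorem \cite[Theorem~0.2]{DemaillyKollar} says that negative powers of holomorphic functions vary continuously in $L^1$, below the integrability threshold. Thus $f'$ is also bounded in $L^{1+\gamma}(U,\nu)$ when $D'$ is close enough to $D$. By \eqref{eq:remez}, each $L^k(\nu)$-norm of $W_0$ is at most a constant times $\log L$. H\"older's inequality gives both required bounds. Hence Proposition~\ref{prop:weight} holds for the perturbed surfaces, and Sections~\ref{sec:local}--\ref{sec:proofs} apply to them.
\end{proof}

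\begin{proof}[Proof of Corollaries~\ref{cor:ergodic} and~\ref{cor:support}]
The Herman ring and the Pesin region both have positive volume, so $\vol$ is not ergodic.

The restriction of $\vol$ to the Pesin region is a hyperbolic invariant measure. By Katok's closing lemma \cite{Katok}, almost every point of this region is a limit of saddle periodic points. Every saddle outside the finitely many periodic curves belongs to $\supp\mu_T$ \cite[Section~8]{CantatSurvey}. This gives the lower bound. The measure $\mu_T$ vanishes on the Herman ring, which gives the upper bound.
\end{proof}

\section{A question on tropical limits}\label{sec:question}

We have not proved the Cantat--Tosatti conjecture for every automorphism. Nor does Theorem~\ref{thm:B} decide whether Cao's particular examples have positive metric entropy, since our proof needs a hyperbolic limit.

We used the special word \eqref{eq:word} to obtain nearly constant expansion, the growth lemma, and Proposition~\ref{prop:templates}. It is natural to ask whether the conclusion needs these properties.

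\begin{question}
Consider a fixed word in $\sigma_x,\sigma_y,\sigma_z$ on a family of surfaces of degree $(2,2,2)$ that degenerates to a tropical sphere. Does its metric entropy always converge to twice the mean Lyapunov exponent of the tropical limit?
\end{question}

\end{document}
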